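\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cx}{\le_{\mathrm{cx}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}

\title{A Convex Comparison Theorem for Negatively Dependent Distributions
and Matrix Chernoff Bounds from Negative Correlation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kyng and Song proved a matrix Chernoff bound for homogeneous Strongly Rayleigh
distributions, and asked whether such distributions match independent ones in all
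regimes. Later work removed their logarithmic loss, under hypotheses that control
the conditional distributions.

We prove a comparison that needs no such control and holds for every convex
function. If $X$ is negatively orthant dependent and $X^*$ has independent
coordinates with the same marginals, then $X-\E X$ is dominated in convex order by
$C(X^*-\E X^*)$, where $C$ is an absolute constant. For binary variables the
hypothesis is the negative correlation used in scalar Chernoff bounds.

As an application, negative correlation alone gives the matrix Chernoff and Bennett
bounds, up to constants. Moment bounds for independent sums that avoid the
dimensional factor transfer as well. This is new even for Strongly Rayleigh
distributions, and we apply it to random spanning trees. We also give lower bounds:
$C$ is at least $2$, Tropp's trace inequality does not hold exactly under negative
correlation, and a bound on Laplace transforms alone does not give the comparison.
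\end{abstract}

\section{Introduction}

Chernoff bounds were first proved for independent variables, but their proof uses
much less than independence. Call a random vector $\xi\in\{0,1\}^m$ with mean $p$
\emph{negatively correlated}, or negatively cylinder dependent, if for every
$S\subseteq[m]$,
\begin{equation}\label{eq:nc}
\Pr[\xi_S=\one]\le\prod_{i\in S}p_i
\qquad\text{and}\qquad
\Pr[\xi_S=\mathbf 0]\le\prod_{i\in S}(1-p_i).
\end{equation}
Panconesi and Srinivasan \cite{ps97} observed that this is enough for the scalar
bounds. The condition is weak and easy to verify, and it is a basic tool in the
analysis of dependent rounding.

For a sum $\sum_i\xi_iA_i$ with matrix coefficients, the scalar argument breaks
down, because the exponential of the sum does not factor. With independent $\xi_i$,
trace inequalities get around this \cite{aw02,t12}. With dependent $\xi_i$, the
known proofs reveal the sample gradually, and need a hypothesis that survives
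conditioning. The Strongly Rayleigh property \cite{bbl09}, which random spanning
trees have, is one such hypothesis. Kyng and Song \cite{ks18} showed that if $\xi$
is $k$-homogeneous and Strongly Rayleigh, the $A_i$ are $n\times n$ with
$0\preceq A_i\preceq RI$, and $\|\sum_ip_iA_i\|\le\mu$, then
\begin{equation}\label{eq:ks}
\Pr\Big[\Big\|\sum_i(\xi_i-p_i)A_i\Big\|\ge\epsilon\mu\Big]
\le n\exp\Big(-\Theta(1)\frac{\epsilon^2\mu}{R(\log k+\epsilon)}\Big).
\end{equation}
They left open whether the independent case can be matched in all regimes.

The strongest reading of this question asks for a comparison with the independent
sum itself. That sum is often much smaller than its Chernoff bound predicts, since
the factor $n$ is wasteful for many families of matrices \cite{bvh16}. We prove
such a comparison, up to an absolute constant. It holds in every norm, it needs
only \eqref{eq:nc}, and it extends to real-valued variables with arbitrary
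integrable marginals.

\subsection{Previous work}

\paragraph{Matrix concentration under dependence.}
Kaufman, Kyng and Sold\`a \cite{kks22} removed the $\log k$ from \eqref{eq:ks} for
$\epsilon\le1$. They assume $\ell_\infty$-independence, a bound on influences under
conditioning. Adamczak and Kavvadias \cite{ak25} extended their method to Bernstein
inequalities. Recently Ercan \cite{e26} proved optimal matrix entropy contraction
for homogeneous Lorentzian distributions, which include the homogeneous Strongly
Rayleigh ones, and derived matrix Chernoff and Bernstein bounds from it. As far as
we know, these are the strongest earlier results in the setting of \eqref{eq:ks}.
Harvey and Olver \cite{ho14} obtained a matrix Chernoff bound for pipage rounding by
following the steps of that algorithm. All of these bounds concern eigenvalues and
carry the dimensional factor, and none applies under \eqref{eq:nc} alone.

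\paragraph{Comparison in convex order.}
Shao \cite{s00} compared convex functions of a scalar sum of negatively associated
variables with the independent case. In high dimension, van Handel \cite{vh25}
showed that a subgaussian vector is dominated in convex order by a multiple of a
Gaussian. Zhao \cite{z26} proved that domination of Laplace transforms implies
convex domination, up to a constant, whenever the dominating law is log-concave.
Bednorz and Martynek \cite{bm26} deduced the same for independent symmetric
variables with log-concave tails. Their theorem gives our comparison when all
marginals are fair coins. Sampling applications have small marginals, and there the
Laplace transform is not enough (Theorem~\ref{thm:lower}(c)).

\paragraph{Suprema of random processes.}
The Bernoulli theorem of Bednorz and Lata{\l}a \cite{bl14} splits a Rademacher
process into a part bounded by chaining and a part with no cancellation. Bednorz and
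Martynek \cite{bm22} proved decompositions of this kind for infinitely divisible and
related processes. Liu and Zadik \cite{lz26}, building on \cite{za26}, reproved the
Bernoulli theorem through estimation in Cauchy noise. Park and Pham \cite{pp24}
settled Talagrand's conjecture on positive selector processes, and their argument
was simplified in \cite{bmm22}. Our proof draws on both lines of work.

\subsection{Our results and techniques}

We write $U\cx V$ if $\E f(U)\le\E f(V)$ for every real-valued convex function $f$.
A random vector $X\in\R^m$ is \emph{negatively orthant dependent} (NOD) if, for all
$S\subseteq[m]$ and all real $r_i$,
\[
\Pr[X_i>r_i\ \forall i\in S]\le\prod_{i\in S}\Pr[X_i>r_i],\qquad
\Pr[X_i\le r_i\ \forall i\in S]\le\prod_{i\in S}\Pr[X_i\le r_i].
\]
For binary vectors this is \eqref{eq:nc}. It holds for every negatively associated
vector, and hence for every Strongly Rayleigh vector, homogeneous or not
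\cite{bbl09}.

\begin{theorem}[First main result, comparison with the independent case]
\label{thm:main}
Let $X\in\R^m$ be integrable and NOD. Let $X^*$ have independent coordinates with
the same marginals as $X$. Then, with $C=10^6$,
\[
X-\E X\ \cx\ C\,(X^*-\E X^*).
\]
\end{theorem}

In particular, for vectors $a_i$ in any normed space, every $L^t$ norm ($t\ge1$) of
$\sum_i(X_i-\E X_i)a_i$ is at most $C$ times its value in the independent case. For
matrices we get the following. Let $h(u)=(1+u)\log(1+u)-u$.

\begin{theorem}[Second main result, matrix bounds from negative correlation]
\label{thm:matrix}
Let $\xi\in\{0,1\}^m$ satisfy \eqref{eq:nc}. Let $A_1,\dots,A_m$ be symmetric
$n\times n$ matrices with $\|A_i\|\le R$. Put $Z=\sum_i(\xi_i-p_i)A_i$, and let
$Z^*$ be the same sum with independent $\xi_i$.
\begin{enumerate}
\item[(a)] If $\|\sum_ip_i(1-p_i)A_i^2\|\le\sigma^2$, then for all $t>0$,
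\[
\Pr[\|Z\|\ge Ct]\le2n\exp\Big(-\frac{\sigma^2}{R^2}\,h\Big(\frac{Rt}{\sigma^2}\Big)\Big).
\]
If all $A_i\succeq0$ and $\|\sum_ip_iA_i\|\le\mu$, then for all $\epsilon>0$,
\[
\Pr[\|Z\|\ge\epsilon\mu]\le
2n\Big(\frac{e^\epsilon}{(1+\epsilon)^{1+\epsilon}}\Big)^{\mu/(C^2R)}.
\]
\item[(b)] Let $\sigma_*^2=\max_{\|x\|_2=1}\sum_ip_i(1-p_i)(x^\top A_ix)^2$. For all
$t\ge1$, with probability at least $1-e^{-t}$,
\[
\|Z\|=O\big(\E\|Z^*\|+\sigma_*\sqrt t+Rt\big).
\]
\end{enumerate}
\end{theorem}

Part (a) improves the exponent in \eqref{eq:ks} to the order of the independent case
for every $\epsilon$, and drops both homogeneity and the Strongly Rayleigh property.
In part (b) the dimension does not appear explicitly. For example, let $A$ be the
adjacency matrix of a random graph with negatively correlated edges and expected
degrees at most $d$. Theorem~\ref{thm:main} and Fact~\ref{fac:indep}(c) give
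$\E\|A-\E A\|=O(\sqrt d+\sqrt{\log n})$, while a matrix Bernstein bound gives
$O(\sqrt{d\log n}+\log n)$.

The same proof shows that, for binary vectors, the estimate behind the scalar
Chernoff bound implies its analogue for every convex function. This covers the
Lorentzian distributions on sets, such as uniform bases of a matroid, which need not
be negatively correlated (Fact~\ref{fac:lor}).

\begin{theorem}[Third main result, scalar bounds suffice for binary vectors]
\label{thm:poisson}
Let $\xi\in\{0,1\}^m$ have mean $p$, and suppose that
\begin{equation}\label{eq:subpoisson}
\E e^{\ip\theta\xi}\le\exp\Big(\sum_ip_i(e^{\theta_i}-1)\Big)
\qquad\text{for all }\theta\in\R^m.
\end{equation}
Then $\xi-p\cx C(N-p)$, where the $N_i$ are independent Poisson variables with means
$p_i$.
\end{theorem}

Next let $G$ be a connected weighted graph on $n$ vertices, with leverage scores
$l_e$ and diagonal matrix of weighted degrees $D$. Let $H$ be the average of $t$
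independent random spanning trees, with the weight of each edge $e$ multiplied by
$1/l_e$. Define $H^*$ in the same way, with each tree replaced by a sample that
contains each edge $e$ independently with probability $l_e$.

\begin{theorem}[Random spanning trees against independent edges]\label{thm:trees}
For every $G$ and $t$, the Laplacians satisfy $L_H-L_G\cx C(L_{H^*}-L_G)$. If
$t\max_el_e\le n^{-\gamma}$ for some $\gamma\in(0,1]$, then the adjacency matrices
satisfy
\[
\E\big\|D^{-1/2}(A_H-A_G)D^{-1/2}\big\|
=O\Big(\frac1{\sqrt t}+\frac{\sqrt{\log n}}{\gamma t}\Big).
\]
\end{theorem}

For fixed $\gamma$ and $t\ge\log n$ this error is $O(1/\sqrt t)$, where the bounds of
\cite{kks22,ak25,e26} give $O(\sqrt{(\log n)/t})$.

Three natural strengthenings of our results are false.

\begin{theorem}[Lower bounds]\label{thm:lower}\leavevmode
\begin{enumerate}
\item[(a)] Theorem~\ref{thm:main} fails for $C<2$, even for homogeneous Strongly
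Rayleigh vectors.
\item[(b)] Tropp's trace inequality \eqref{eq:tropp} can fail for
$Z_i=(\xi_i-p_i)A_i$, with $\xi$ negatively correlated and all $A_i\succeq0$.
\item[(c)] Theorem~\ref{thm:poisson} fails for every constant $C$ if $\{0,1\}^m$ is
replaced by $[0,\infty)^m$.
\end{enumerate}
\end{theorem}

\begin{remark}
We have not optimized $C$, and we do not know whether $C=2$ suffices for Strongly
Rayleigh vectors. Where both apply, the tail bounds of \cite{e26} have much better
constants than Theorem~\ref{thm:matrix}(a). The results of \cite{kks22,ak25} also
cover positively dependent distributions that ours do not.
\end{remark}

\paragraph{Techniques.}
As in \cite{vh25,lz26}, we fix the law of a random vector $\theta$ and study the
largest correlation $W$ that it can have with the independent vector. It is enough
to show that the correlation of $\theta$ with $X$ is $O(W)$. There are three steps.

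First, if $W$ is small, then $\theta$ can be estimated from noisy observations of a
few random coordinates. The Cauchy noise, and the idea of differentiating an
absolute-deviation objective in the noise level, are due to Liu and Zadik
\cite{lz26}. We use a one-sided objective and random multipliers, which lets us
handle sparse and asymmetric marginals.

Second, we chain these estimates with clipped increments. The chained part is
controlled by a scalar Laplace bound, and the remainder is small on average.

Third, $X$ could still select the rare places where the remainder is large. We show
that the independent vector can then select them too. This step recasts the fragment
argument of \cite{pp24}, with the truncated weights of \cite{bmm22}, as an exchange
argument for an optimal coupling.

\section{Notation}

We write $[m]=\{1,\dots,m\}$, $x\wedge y=\min(x,y)$ and $x_+=\max(x,0)$. Logarithms
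are natural, and $O(\cdot)$ hides absolute constants. For a matrix, $\|\cdot\|$ is
the spectral norm and $\preceq$ is the semidefinite order. For a random vector $V$
we put $V^\circ=V-\E V$. For a vector $w$ and a set $S$ we put
$w(S)=\sum_{e\in S}w_e$.

If $q$ is a distribution on a finite set, then $q[g]=\sum_xq(x)g(x)$. When $g$ is a
random function, this averages only over its argument $x$. Mutual information is
denoted $I(\cdot\,;\cdot)$.

\section{Preliminaries}

\subsection{Standard tools}

\begin{fact}[Convex order, see \cite{ss07}]\label{fac:cx}
The relation $\cx$ is preserved by linear maps. For two vectors with independent
coordinates, it holds if it holds in each coordinate. If $V$ is centered and
$0\le c\le c'$, then $cV\cx c'V$.

For a centered real variable $U$, let $M_U(\alpha)$ be the integral of its quantile
function over $[1-\alpha,1]$. Then $U\cx U'$ if and only if $M_U\le M_{U'}$ on
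$[0,1]$. The map $U\mapsto M_U$ is additive over nondecreasing functions of a common
variable.
\end{fact}

\begin{fact}[Entropy]\label{fac:entropy}\leavevmode
\begin{enumerate}
\item[(a)] If $\Phi$ is bounded and $V'$ is a copy of $V$ independent of $O$, then
\[
\E\Phi(V,O)\le I(V;O)+\E\log\E\big[e^{\Phi(V',O)}\mid O\big].
\]
\item[(b)] For any distribution $P$, the information $I(\theta;O)$ is at most the
expected relative entropy of the law of $O$ given $\theta$ with respect to $P$.
\item[(c)] Two Cauchy laws of scale $s$ whose centers differ by $r$ have relative
entropy $\log(1+r^2/(4s^2))$.
\end{enumerate}
\end{fact}

Part (a) is the Gibbs variational inequality applied given $O$, and (b) follows from
the nonnegativity of relative entropy. For (c), the Poisson integral formula gives
$\E\log(1+(\zeta-d)^2)=\log(4+d^2)$ for a standard Cauchy variable $\zeta$.

\begin{fact}[Independent random matrices]\label{fac:indep}
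Let $Z_i$ be independent, centered, symmetric $n\times n$ matrices with
$\|Z_i\|\le R$, and let $Z^*=\sum_iZ_i$.
\begin{enumerate}
\item[(a)] \cite{t12} We have
\begin{equation}\label{eq:tropp}
\E\tr\exp\Big(\sum_iZ_i\Big)\le\tr\exp\Big(\sum_i\log\E e^{Z_i}\Big).
\end{equation}
If $\|\sum_i\E Z_i^2\|\le\sigma^2$ and $\lambda>0$, then
$\E\tr e^{\lambda Z^*}\le n\exp\big(\frac{\sigma^2}{R^2}(e^{\lambda R}-1-\lambda R)\big)$.
\item[(b)] (Talagrand's inequality, in the form of \cite{glz00}.) Let
$\sigma_*^2=\max_{\|x\|_2=1}\sum_i\E(x^\top Z_ix)^2$. For $t\ge1$,
$(\E\|Z^*\|^t)^{1/t}=O(\E\|Z^*\|+\sigma_*\sqrt t+Rt)$.
\item[(c)] \cite{bvh16} Let $M$ be a symmetric $n\times n$ matrix whose entries on
and above the diagonal are independent, centered, and at most $b$ in absolute value.
If the variances in each row sum to at most $v$, then
$\E\|M\|=O(\sqrt v+b\sqrt{\log n})$.
\end{enumerate}
\end{fact}

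\subsection{Negative dependence}

\begin{fact}\label{fac:nod}
The NOD property is preserved by concatenating independent vectors. It is also
preserved by coordinatewise maps that are all nondecreasing or all nonincreasing.
If $X$ is NOD with finitely many values, and the functions $h_i\ge0$ are all
nondecreasing or all nonincreasing, then $\E\prod_ih_i(X_i)\le\prod_i\E h_i(X_i)$.
\end{fact}
\begin{proof}
The closure properties follow from the definition. For the inequality, write each
$h_i(X_i)$ as a nonnegative combination of $1$ and indicators $\one\{X_i>r\}$
(respectively $\one\{X_i\le r\}$), and expand the product.
\end{proof}

\begin{fact}[See \cite{ajkpv21}]\label{fac:lor}
If $g(z)=\E\prod_iz_i^{\xi_i}$ is homogeneous of degree $k\ge1$ and log-concave on
the positive orthant, then $\xi$ satisfies \eqref{eq:subpoisson}.
\end{fact}
\begin{proof}
The function $g^{1/k}$ is concave, so it lies below its tangent plane at $\one$.
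Hence $g(z)\le(1+\frac1k\sum_ip_i(z_i-1))^k\le\exp(\sum_ip_i(z_i-1))$.
\end{proof}

\subsection{Random spanning trees}

A random spanning tree of a graph with edge weights $w_e$ is drawn with probability
proportional to the product of its weights. The leverage score of $e$ is
$l_e=w_eR_e$, where $R_e$ is the effective resistance between its endpoints.

\begin{fact}\label{fac:tree}
The edge indicators of a random spanning tree are Strongly Rayleigh \cite{bbl09},
with means $l_e$. If $v$ is an endpoint of $e$ with weighted degree $d_v$, then
$R_e\ge1/d_v$.
\end{fact}

The last bound follows by identifying all vertices other than $v$, which cannot
increase resistance.

\section{A Convex Comparison Theorem for Negatively Dependent Distributions}

We first isolate the two properties that the proof uses. In this section,
$Y=(Y_1,\dots,Y_m)$ has independent coordinates. The law $q_i$ of $Y_i$ has finite
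support $\mathcal X_i\subset[0,\infty)$, and $q_i(0)\ge1/2$.

\begin{definition}[$K$-controlled vector]
Let $K\ge1$. Let $X$ take values in $\prod_i\mathcal X_i$, with marginal laws
$\nu_i$. We say that $X$ is \emph{$K$-controlled} by $Y$ if the following hold.
\begin{enumerate}
\item[(S)] For every $S\subseteq[m]$ and all positive $x_i\in\mathcal X_i$,
\[
\Pr[X_i=x_i\ \forall i\in S]\le\prod_{i\in S}Kq_i(x_i).
\]
\item[(L)] If each $g_i:\mathcal X_i\to[-1,1]$ is monotone, in either direction, and
$g_i(0)=0$, then
\[
\E\exp\Big(\frac1K\sum_i\big(g_i(X_i)-\nu_i[g_i]\big)\Big)
\le\exp\Big(\sum_iq_i[g_i^2]\Big).
\]
\end{enumerate}
\end{definition}

Since $e^z\le1+z+z^2$ on $[-1,1]$, for $|g|\le1$ we have
\begin{equation}\label{eq:onedim}
\E e^{g(Y_i)-q_i[g]}\le e^{q_i[g^2]}.
\end{equation}
So $Y$ itself satisfies (L) with $K=1$.

\begin{theorem}\label{thm:controlled}
If $X$ is $K$-controlled by $Y$, then $X^\circ\cx4\cdot10^4K\,Y^\circ$.
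\end{theorem}

\begin{definition}[Width]
Let $\theta$ be a random vector with finite support $\Theta\subset\R^m$. Its
\emph{width} $W(\theta)$ is the maximum of $\E\ip\theta{Y^\circ}$ over all couplings
of $\theta$ and $Y$.
\end{definition}

The independent coupling shows that $W(\theta)\ge0$. By linear programming duality
for the transportation problem, there is a function $b:\Theta\to\R$ with
\begin{equation}\label{eq:dual}
W(\theta)=\E\max_{t\in\Theta}\big(\ip t{Y^\circ}+b(t)\big)-\E b(\theta).
\end{equation}

\subsection{Estimation from sparse observations}

\begin{definition}[Observation]
Let $a_i$ equal each positive $x\in\mathcal X_i$ with probability $2q_i(x)$, and
equal $0$ otherwise. Let $\zeta_i$ be standard Cauchy. All of these are independent
of each other and of $\theta$. An \emph{observation at noise level $s>0$} is
$O=(O_1,\dots,O_m)$, where
\[
O_i=(a_i,y_i),\qquad y_i=a_i\theta_i+s\zeta_i .
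\]
The \emph{risk} of an estimator $\hat\theta=\hat\theta(O)$ is
\[
\sum_i\E\sum_xq_i(x)\min\Big\{1,\frac{x^2(\theta_i-\hat\theta_i)^2}{s^2}\Big\}.
\]
\end{definition}

\begin{lemma}\label{lem:risk}
There are $c\in[1,2]$ and, for each level $s\in\{c2^j:j\in\mathbb Z\}$, an estimator
with risk $\delta(s)$, such that $\sum_ss\,\delta(s)\le37\,W(\theta)$.
\end{lemma}
\begin{proof}
Use the same $\theta,a,\zeta$ at all levels. Realize $Y$ as
$Y_i=a_i\one\{\zeta_i>0\}$, which has the correct law and is independent of
$\theta$. Put $\ell(d,z)=d\wedge z-0\wedge z$ and
\[
F(s)=\max_{t\in\Theta}\Big\{b(t)-b(\theta)-\ip{t-\theta}{\E Y}
+\sum_i\ell\big(a_i(t_i-\theta_i),s\zeta_i\big)\Big\}.
\]
Up to a term that does not depend on $t$, the expression in braces equals
$b(t)-\ip t{\E Y}+\sum_i(a_it_i)\wedge y_i$. So its first maximizer $\hat t$, in a
fixed ordering of $\Theta$, is a function of the observation at level $s$.

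Taking $t=\theta$ shows that $F(s)\ge0$. Almost surely, for all large $s$,
\[
F(s)=\max_{t\in\Theta}\big(\ip t{Y^\circ}+b(t)\big)-b(\theta)-\ip\theta{Y^\circ}.
\]
The right side has mean $W(\theta)$ by \eqref{eq:dual}. The function $F$ is
continuous and piecewise linear. Away from its breakpoint, the derivative of
$s\mapsto\ell(d,s\zeta)$ is $|\zeta|$ if $s\zeta$ lies strictly between $0$ and $d$,
and is $0$ otherwise. Therefore, for all but finitely many $s$,
\[
F'(s)=\sum_iD_i(s),\qquad
D_i(s)=|\zeta_i|\,\one\{y_i\text{ lies strictly between }a_i\theta_i\text{ and }a_i\hat t_i\}.
\]
Put $\rho(s)=\sum_i\E D_i(s)$. Integrating and taking expectations gives
\begin{equation}\label{eq:area}
\int_0^\infty\rho(s)\,ds\le W(\theta).
\end{equation}

We now find an estimator at level $s$ with risk at most $8\pi\rho(s)$. Fix $i$.
Condition on the other coordinates $O_{-i}$ of the observation, and on $a_i=x>0$.
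Then $x\hat t_i/s=\psi(y_i/s)$ for a function $\psi$ with finitely many values. Given
also $x\theta_i/s=\alpha$, the mean of $D_i(s)$ is
\[
\phi(\alpha)=\int\frac{|y-\alpha|}{\pi(1+(y-\alpha)^2)}\,
\one\{y\text{ lies strictly between }\alpha\text{ and }\psi(y)\}\,dy .
\]
Let $\alpha<\beta$ and $d=\beta-\alpha$. For almost every $y\in(\alpha,\beta)$ we
have $\psi(y)\ne y$. Such a $y$ contributes to $\phi(\alpha)$ if $\psi(y)>y$, and to
$\phi(\beta)$ if $\psi(y)<y$. Hence
\[
\phi(\alpha)+\phi(\beta)\ge\int_\alpha^\beta\frac{(y-\alpha)\wedge(\beta-y)}{\pi(1+d^2)}\,dy
=\frac{d^2}{4\pi(1+d^2)}\ge\frac{1\wedge d^2}{8\pi}.
\]
Average this over two independent samples $\theta_i,\theta_i'$ from the law of
$\theta_i$ given $O_{-i}$, a law that does not depend on $a_i$. Since
$\Pr[a_i=x]=2q_i(x)$, we get
\[
8\pi\,\E[D_i(s)\mid O_{-i}]\ge
\E\Big[\sum_xq_i(x)\min\Big\{1,\frac{x^2(\theta_i-\theta_i')^2}{s^2}\Big\}\ \Big|\ O_{-i}\Big].
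\]
Let $\hat\theta_i(O_{-i})$ be a value of $\theta_i'$ that minimizes the conditional
mean on the right. This estimator has risk $\delta(s)\le8\pi\rho(s)$.

Finally, $\int_1^2\sum_jc2^j\rho(c2^j)\,\frac{dc}c=\int_0^\infty\rho(s)\,ds$. By
\eqref{eq:area}, the inner sum is at most $W(\theta)/\log2$ for some $c$. The lemma
follows because $8\pi/\log2<37$.
\end{proof}

\subsection{Chaining with clipped increments}

We start with a deterministic statement about a sequence of errors.

\begin{claim}\label{cla:clip}
Let $s_k=2^{-k}s_0$, and let $e_0,e_1,\dots$ be real numbers with $|e_0|\le s_0$. For
$k\ge1$, let $d_k$ be the point of $[-3s_k,3s_k]$ nearest to $e_{k-1}-e_k$. Put
\[
r_k=e_0-\sum_{j=1}^kd_j,\qquad
\epsilon_k=1\wedge\frac{e_k^2}{s_k^2},\qquad
\Delta=\sum_{k\ge0}s_k\epsilon_k .
\]
Then
\[
|r_\infty|\le8\Delta,\qquad
\sum_{k\ge1}\frac{d_k^2}{s_k}\le\frac{27}2\Delta,\qquad
\sum_{k\ge1}s_k\log\Big(1+\frac{r_{k-1}^2}{4s_k^2}\Big)\le6\Delta .
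\]
\end{claim}
\begin{proof}
Let $\kappa\ge1$ be the first index with $|e_\kappa|>s_\kappa$. If there is none, put
$\kappa=\infty$ and $s_\kappa=0$. No clipping occurs before $\kappa$, so $r_k=e_k$
for $k<\kappa$. For $k\ge\kappa$ we have
$|r_k|\le2s_\kappa+\sum_{j\ge\kappa}3s_j=8s_\kappa$. Since $s_\kappa\le\Delta$, the
first bound follows.

Next, $d_k^2\le9s_k^2\max(\epsilon_k,\epsilon_{k-1})$. If the maximum is $1$, this
holds by clipping. Otherwise it follows from $|d_k|\le|e_k|+|e_{k-1}|$. So the second
sum is at most $9(\Delta+\Delta/2)$.

The third sum equals $\frac12\sum_{k\ge0}s_k\log(1+r_k^2/s_k^2)$. It is at most
\[
\frac12\sum_{k<\kappa}s_k\epsilon_k+\frac{s_\kappa}2\sum_{j\ge0}2^{-j}\log(65\cdot4^j)
=\frac12\sum_{k<\kappa}s_k\epsilon_k+s_\kappa\log260\le6\Delta .\qedhere
\]
\end{proof}

\begin{lemma}[Decomposition]\label{lem:dec}
Let $W>W(\theta)$ and fix $\theta^0\in\Theta$. There are functions
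$u_i,v_i:\mathcal X_i\to\R$, determined by $\theta$ and vanishing at $0$, such that
\[
x(\theta_i-\theta_i^0)=u_i(x)+v_i(x)
\]
and the following hold.
\begin{enumerate}
\item[(I)] $\sum_i\E q_i[|v_i|]\le304\,W$.
\item[(II)] Let $V$ satisfy (L) with constant $K$, and have marginal laws $\nu_i$.
Under every coupling of $V$ and $\theta$,
\[
\Big|\E\sum_i\big(u_i(V_i)-\nu_i[u_i]\big)\Big|\le3000\,KW .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a level $s_0$ from Lemma~\ref{lem:risk} so large that
$x|\theta_i-\theta_i^0|\le s_0$ always holds and
$\sum_i\E q_i[x^2(\theta_i-\theta_i^0)^2]\le s_0W$. For $k\ge1$, let $O^k$ be an
observation at level $s_k=2^{-k}s_0$, made with fresh randomness. Let $\theta^k$ be
the estimator that Lemma~\ref{lem:risk} computes from $O^k$.

For each $i$ and $x\in\mathcal X_i$, apply Claim~\ref{cla:clip} to
$e_k=x(\theta_i-\theta_i^k)$. Denote the resulting quantities by $d_{i,k}(x)$,
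$r_{i,k}(x)$ and $\Delta_i(x)$. By Lemma~\ref{lem:risk} and the choice of $s_0$,
\[
\bar\Delta:=\sum_i\E q_i[\Delta_i]\le38\,W .
\]
Define
\[
u_i(x)=\E\Big[\sum_{k\ge1}d_{i,k}(x)\ \Big|\ \theta\Big],\qquad
v_i(x)=\E[r_{i,\infty}(x)\mid\theta].
\]
These sum to $x(\theta_i-\theta_i^0)$. The first bound of Claim~\ref{cla:clip} gives
(I).

For (II), take the randomness in the observations to be independent of $(\theta,V)$.
The function $d_{i,k}$ is a clipping of $x\mapsto x(\theta_i^k-\theta_i^{k-1})$. So
it is monotone, vanishes at $0$, and is determined by
$O^{\le k}=(O^1,\dots,O^k)$.

We first bound $I_k=I(\theta;O^{\le k})$, where $I_0=0$. Apply
Fact~\ref{fac:entropy}(b) to $O^k$, conditionally on $O^{\le k-1}$. As the reference
law take a product in which $a_i$ has its true law and, given $a_i$, the variable
$y_i$ is Cauchy with scale $s_k$ and center
$a_i\theta_i^0+\sum_{j<k}d_{i,j}(a_i)$. This center differs from $a_i\theta_i$ by
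$r_{i,k-1}(a_i)$. The chain rule and Fact~\ref{fac:entropy}(c) give
\[
I_k-I_{k-1}\le2\sum_i\E q_i\Big[\log\Big(1+\frac{r_{i,k-1}^2}{4s_k^2}\Big)\Big].
\]
By the third bound of Claim~\ref{cla:clip},
\begin{equation}\label{eq:info}
\sum_{k\ge1}s_kI_k=2\sum_{k\ge1}s_k(I_k-I_{k-1})\le24\bar\Delta .
\end{equation}

Now apply Fact~\ref{fac:entropy}(a) and (L) with $g_i=\pm d_{i,k}/(3s_k)$. Data
processing gives $I(V;O^{\le k})\le I_k$, so
\[
\Big|\E\sum_i\big(d_{i,k}(V_i)-\nu_i[d_{i,k}]\big)\Big|
\le K\Big(3s_kI_k+\frac1{3s_k}\sum_i\E q_i[d_{i,k}^2]\Big).
\]
By \eqref{eq:info} and the second bound of Claim~\ref{cla:clip}, the sum of the right
side over $k$ is at most $(72+\frac92)K\bar\Delta\le3000KW$. The observations are
independent of $V$ given $\theta$. So replacing $\sum_kd_{i,k}$ by $u_i$ does not
change the expectation, and (II) follows.
\end{proof}

\subsection{Selecting the remainder with an independent vector}

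\begin{lemma}\label{lem:fragment}
Let $\Omega$ be finite, and let $Q\subseteq\Omega$ contain each $e$ independently
with probability $q_e\in(0,1)$. Let $w\in[0,\infty)^\Omega$ be a random vector with
finitely many values. Suppose that its support $\Xi$ satisfies
\[
\Pr[S\subseteq\Xi]\le\prod_{e\in S}\frac{q_e}4\qquad\text{for all }S\subseteq\Omega .
\]
Then there is a coupling of $w$ and $Q$ with $\E w(Q)\ge\frac12\E w(\Omega)$.
\end{lemma}
\begin{proof}
For $\tau\ge0$ let $\Lambda_\tau(w)=\{e:w_e>\tau\}$. Call a joint law of
$(Q,\Xi,w')$ \emph{$\tau$-admissible} if $Q$ and $\Xi$ are independent with their
given laws, $w'$ has the law of $w$, and
\[
\Lambda_\tau(w')\subseteq Q\cup\Xi\quad\text{almost surely}.
\]
These laws form a polytope that grows with $\tau$. It is nonempty, since we may take
$w'=w$ independent of $Q$. Let $\Psi(\tau)$ be the maximum of $\E(w'\wedge\tau)(Q)$
over this polytope. Then $\Psi$ is nondecreasing and $\Psi(0)=0$.

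Fix $\tau>0$ that is not a possible value of any $w_e$, and take an optimal
$\tau$-admissible law. We claim that
\begin{equation}\label{eq:half}
\E|\Lambda_\tau(w')\cap Q|\ge\tfrac12\E|\Lambda_\tau(w)| .
\end{equation}
Put $T=\Lambda_\tau(w')\setminus Q$ and $U=Q\cup T$. Note that $T\subseteq\Xi$. Draw
$w''$ from the law of $w'$ given $U$, independently of everything else given $U$.
Then $(w'',U)$ has the law of $(w',U)$. So
$\Lambda_\tau(w'')\subseteq U\subseteq Q\cup\Xi$, and the law of $(Q,\Xi,w'')$ is
$\tau$-admissible. Its value is
\begin{align*}
\E(w''\wedge\tau)(Q)
&=\E(w'\wedge\tau)(U)-\E(w''\wedge\tau)(T)\\
&=\Psi(\tau)+\tau\E|T|-\E(w''\wedge\tau)(T)\\
&=\Psi(\tau)+\E\sum_{e\in T}(\tau-w''_e)_+ .
\end{align*}
By optimality the last term is zero. No $w''_e$ equals $\tau$, so
$T\subseteq\Lambda_\tau(w'')$ almost surely.

For each possible value $u$ of $U$, let $B(u)$ be a possible value of
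$\Lambda_\tau(w')$ given $U=u$ that has the fewest elements. Since $T$ and $w''$ are
independent given $U$, almost surely
\[
T\subseteq B(U)\qquad\text{and}\qquad|B(U)|\le|\Lambda_\tau(w')| .
\]
For $S\subseteq u$, the independence of $Q$ and $\Xi$ gives
\[
\Pr[U=u,\,T=S]\le\Pr[Q=u\setminus S]\Pr[S\subseteq\Xi]\le4^{-|S|}\Pr[Q=u].
\]
Summing over $u$ and over the $2^{|B(u)|}$ subsets $S$ of $B(u)$, we obtain
$\E[4^{|T|}2^{-|B(U)|}]\le1$. By Jensen's inequality,
$2\E|T|\le\E|B(U)|\le\E|\Lambda_\tau(w)|$. This proves \eqref{eq:half}.

Let $\tau_1<\dots<\tau_J$ be the possible positive values of the coordinates of $w$,
and let $\tau_0=0$. For $\tau\in(\tau_{j-1},\tau_j)$, an optimal $\tau$-admissible
law is also $\tau_j$-admissible. So \eqref{eq:half} gives
\[
\Psi(\tau_j)\ge\Psi(\tau_{j-1})+\tfrac12(\tau_j-\tau)\,\E|\{e:w_e\ge\tau_j\}| .
\]
Let $\tau\downarrow\tau_{j-1}$ and sum over $j$. We get
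$\Psi(\tau_J)\ge\frac12\E w(\Omega)$, and an optimal law at $\tau_J$ gives the
coupling.
\end{proof}

\begin{lemma}\label{lem:couple}
Let $X$ satisfy (S) and be coupled with $\theta$. Let $v_i:\mathcal X_i\to\R$ be
functions determined by $\theta$, with $v_i(0)=0$. Then there is a coupling of
$\theta$ and $Y$ such that
\[
\E\sum_iv_i(Y_i)\ge\frac1{8K}\E\sum_iv_i(X_i)_+-2\sum_i\E q_i[|v_i|].
\]
\end{lemma}
\begin{proof}
Let $\Omega=\{(i,x):x\in\mathcal X_i,\ x>0\}$ and $q_{(i,x)}=q_i(x)$. Keep each pair
$(i,X_i)$ with $X_i>0$ independently with probability $1/(4K)$. Set
$w_{(i,x)}=v_i(x)_+$ for the kept pairs, and $w_{(i,x)}=0$ for all others. By (S),
Lemma~\ref{lem:fragment} applies to $w$. Sampling $Q$ given $w$ from the resulting
coupling, we get
\[
\E w(Q)\ge\frac1{8K}\E\sum_iv_i(X_i)_+ .
\]

Let $Q_i$ be the set of pairs in $Q$ with first entry $i$. We replace $Q_i$ by $Y_i$
for $i=1,\dots,m$ in turn, keeping the $m$ variables independent. At step $i$, let
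$\mathcal G=(Y_1,\dots,Y_{i-1},Q_{i+1},\dots,Q_m)$. At most one pair $(i,x)\in Q_i$
has positive weight. Set $\chi=x$ if there is one, and $\chi=0$ otherwise. Since
$Q_i$ is independent of $\mathcal G$, we have
$\Pr[\chi=x\mid\mathcal G]\le q_i(x)$ for $x>0$. Hence
$\Pr[\chi=0\mid\mathcal G]\ge1/2$.

If $\chi>0$, set $Y_i=\chi$. Otherwise use fresh randomness to set $Y_i=x>0$ with
probability
\[
\frac{q_i(x)-\Pr[\chi=x\mid\mathcal G]}{\Pr[\chi=0\mid\mathcal G]}\le2q_i(x),
\]
and $Y_i=0$ with the remaining probability $q_i(0)/\Pr[\chi=0\mid\mathcal G]$. Then
$Y_i$ has law $q_i$ and is independent of $\mathcal G$. Moreover
$\E v_i(Y_i)\ge\E w(Q_i)-2\E q_i[|v_i|]$. Summing over $i$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:controlled}]
Let $\theta$ be any function of $X$ with values in $\R^m$. Take $W>W(\theta)$, and
let $u_i,v_i$ be as in Lemma~\ref{lem:dec}. Under the coupling of
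Lemma~\ref{lem:couple},
\[
\E\sum_iv_i(Y_i)
=\E\ip\theta{Y^\circ}-\E\sum_i\big(u_i(Y_i)-q_i[u_i]\big)+\sum_i\E q_i[v_i]
\le3305\,W .
\]
Here we used the definition of width, (II) for $Y$ with constant $1$, and (I).
Lemma~\ref{lem:couple} now gives
\[
\E\sum_iv_i(X_i)\le8K(3305+608)W=31304\,KW .
\]
By (S) we have $\nu_i[|v_i|]\le Kq_i[|v_i|]$. Using (II) for $X$ and (I) again,
\[
\E\ip\theta{X^\circ}
=\E\sum_i\big(u_i(X_i)-\nu_i[u_i]\big)+\E\sum_i\big(v_i(X_i)-\nu_i[v_i]\big)
\le(3000+31304+304)KW .
\]
Letting $W\downarrow W(\theta)$, we get $\E\ip\theta{X^\circ}\le c\,W(\theta)$ with
$c=4\cdot10^4K$.

Given a convex $f$, let $\theta$ be a subgradient of $f$ at $X^\circ/c$. Sample $Y$
given $\theta$ from a coupling that attains $W(\theta)$. Then
\[
\E f(Y^\circ)\ge\E f(X^\circ/c)+\E\ip\theta{Y^\circ-X^\circ/c}\ge\E f(X^\circ/c).\qedhere
\]
\end{proof}

\subsection{Main results}

Call a variable $V\ge0$ with finitely many values \emph{lacunary} if
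$\Pr[V>0]\le1/2$ and $\Pr[V\ge x]\le2\Pr[V=x]$ for each of its positive values $x$.

\begin{lemma}\label{lem:lacunary}
Let $V$ be NOD with lacunary coordinates, and let $V^*$ have independent coordinates
with the same marginals. Then $V^\circ\cx8\cdot10^4\,(V^*)^\circ$.
\end{lemma}
\begin{proof}
We check that $V$ is $2$-controlled by $V^*$. Condition (S) holds because
\[
\Pr[V_i=x_i\ \forall i\in S]\le\prod_{i\in S}\Pr[V_i\ge x_i]\le\prod_{i\in S}2q_i(x_i).
\]
For (L), separate the nondecreasing $g_i$ from the others by the Cauchy--Schwarz
inequality. Applying Fact~\ref{fac:nod} to each group gives
\[
\E\exp\Big(\frac12\sum_i\big(g_i(V_i)-q_i[g_i]\big)\Big)
\le\prod_i\big(\E e^{g_i(V_i)-q_i[g_i]}\big)^{1/2}.
\]
Now use \eqref{eq:onedim} and Theorem~\ref{thm:controlled}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that $X$ has finitely many values. Put $\beta_i(r)=\Pr[X_i>r]$. For
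$l\ge1$ define
\begin{align*}
J_{i,l}&=\{r:2^{-l-1}<\beta_i(r)\le2^{-l}\},\\
J_{i,-l}&=\{r:\beta_i(r)>\tfrac12,\ \ 2^{-l-1}<1-\beta_i(r)\le2^{-l}\}.
\end{align*}
We ignore the empty sets. The others are finitely many intervals, of lengths
$|J_{i,l}|$, and they partition $[\min X_i,\max X_i)$. Choose a threshold $r_{i,l}$
uniformly in each $J_{i,l}$, independently of $X$. Split the nonzero integers into
four classes $\Gamma$ by sign and parity, and put
\[
V_i^\Gamma=\sum_{l\in\Gamma}|J_{i,l}|\,\one\{X_i>r_{i,l}\}.
\]
The average of $\sum_\Gamma V_i^\Gamma$ over the thresholds is $X_i-\min X_i$. By
Jensen's inequality, it is enough to fix the thresholds and a class, write
$V=V^\Gamma$, and prove $4V^\circ\cx C(X^*)^\circ$.

Suppose the class is positive. Then $V$ is NOD and $\Pr[V_i>0]\le1/2$. Each positive
value $x$ of $V_i$ corresponds to an $l\in\Gamma$ with
$\{V_i\ge x\}=\{X_i>r_{i,l}\}$. This event has probability more than $2^{-l-1}$,
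while $\Pr[V_i>x]\le2^{-l-2}$. So $V_i$ is lacunary. If the class is negative, the
same argument applies to the variables
$\sum_{l\in\Gamma}|J_{i,l}|\one\{X_i\le r_{i,l}\}$, which differ from $-V_i$ by
constants. In both cases Lemma~\ref{lem:lacunary} gives
\begin{equation}\label{eq:class}
V^\circ\cx8\cdot10^4\,(V^*)^\circ .
\end{equation}

Next we show that $V_i^\circ\cx2X_i^\circ$. For $\alpha\in[0,1]$, let
$c_\alpha(\beta)=\alpha\wedge\beta-\alpha\beta$. In the notation of
Fact~\ref{fac:cx},
\[
M_{X_i^\circ}(\alpha)=\int c_\alpha(\beta_i(r))\,dr,\qquad
M_{V_i^\circ}(\alpha)=\sum_{l\in\Gamma}|J_{i,l}|\,c_\alpha(\beta_i(r_{i,l})).
\]
The function $c_\alpha$ is concave and vanishes at $0$ and $1$. So
$c_\alpha(\beta)/\beta$ is nonincreasing and $c_\alpha(\beta)/(1-\beta)$ is
nondecreasing. On each $J_{i,l}$, both $\beta_i$ and $1-\beta_i$ vary by a factor of
at most $2$. Hence so does $c_\alpha(\beta_i)$, and
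$M_{V_i^\circ}\le2M_{X_i^\circ}$.

By Fact~\ref{fac:cx} we get $(V^*)^\circ\cx2(X^*)^\circ$. Together with
\eqref{eq:class}, this gives $4V^\circ\cx6.4\cdot10^5\,(X^*)^\circ$, as required.

For general $X$, round each coordinate down to a multiple of $1/j$ and clip it to
$[-j,j]$. This preserves the NOD property. The rounded versions of $X$ and $X^*$
converge in $L^1$ as $j\to\infty$, so the inequality holds for every Lipschitz convex
$f$. Any convex $f$ is an increasing limit of finite maxima of affine functions, and
monotone convergence finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
By Theorem~\ref{thm:main}, $Z/C\cx Z^*$. The function
$M\mapsto\tr e^{\lambda M}+\tr e^{-\lambda M}$ is convex on symmetric matrices. So
Markov's inequality and Fact~\ref{fac:indep}(a) give
\[
\Pr[\|Z\|\ge Ct]\le2n\exp\Big(-\lambda t+\frac{\sigma^2}{R^2}(e^{\lambda R}-1-\lambda R)\Big).
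\]
Taking $\lambda=R^{-1}\log(1+Rt/\sigma^2)$ proves the first bound in (a). If all
$A_i\succeq0$, we may take $\sigma^2=R\mu$ and $t=\epsilon\mu/C$. The second bound
follows because $h(u)/u^2$ is nonincreasing, so that
$h(\epsilon/C)\ge h(\epsilon)/C^2$.

For (b), use the convex function $M\mapsto\|M\|^t$ and Fact~\ref{fac:indep}(b). By
Markov's inequality, $\|Z\|$ exceeds $e(\E\|Z\|^t)^{1/t}$ with probability at most
$e^{-t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
Discard the coordinates with $p_i=0$, and let the $Y_i$ be independent Bernoulli
variables with means $p_i/2$. We check that $\xi$ is $6$-controlled by $Y$.

In \eqref{eq:subpoisson}, take $\theta_i=\log(1/p_i)$ for $i\in S$ and $\theta_i=0$
otherwise. This gives $\Pr[\xi_S=\one]\le\prod_{i\in S}ep_i$, which implies (S). For
$|\theta_i|\le1$, \eqref{eq:subpoisson} gives
$\E e^{\ip\theta{\xi-p}/6}\le\exp(\sum_ip_i\theta_i^2/36)$, which implies (L).

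Theorem~\ref{thm:controlled} now gives $\xi-p\cx CY^\circ$. A Bernoulli variable is
dominated in convex order by the Poisson variable with the same mean. Adding an
independent centered Poisson variable with parameter $p_i/2$ shows that
$Y_i^\circ\cx N_i-p_i$. By Fact~\ref{fac:cx}, $Y^\circ\cx N-p$.
\end{proof}

\section{Applications to Random Spanning Trees}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
By Facts~\ref{fac:nod} and~\ref{fac:tree}, the edge indicators of the $t$ trees form
an NOD vector. Both $L_H-L_G$ and $A_H-A_G$ are linear functions of the centered
indicators. So Theorem~\ref{thm:main} gives the first statement. It also reduces the
second to a bound on $\E\|M\|$, where $M=D^{-1/2}(A_{H^*}-A_G)D^{-1/2}$.

The entry of $M$ at an edge $e=uv$ is $b_e(N_e-\E N_e)$. Here the $N_e$ are
independent, $N_e\sim\mathrm{Binomial}(t,l_e)$, and by Fact~\ref{fac:tree},
\[
b_e=\frac1{tR_e\sqrt{d_ud_v}}\le\frac1t,\qquad
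\operatorname{Var}(b_eN_e)\le\frac{w_e}{tR_ed_ud_v}\le\frac{w_e}{td_u}.
\]
Thus the variances in each row sum to at most $1/t$.

Let $j=\lceil2/\gamma\rceil$. Write $N_e=N_e\wedge j+(N_e-j)_+$, and split
$M=M_1+M_2$ into the two corresponding centered matrices. Truncation does not
increase variance, so Fact~\ref{fac:indep}(c) gives
$\E\|M_1\|=O(1/\sqrt t+j\sqrt{\log n}/t)$. For the second part,
\[
\E(N_e-j)_+\le\E\binom{N_e}{j+1}\le(tl_e)^{j+1}\le n^{-2}.
\]
Summing over the edges gives $\E\|M_2\|\le1/t$.
\end{proof}

\begin{remark}
After the usual normalization by $L_G$, Theorem~\ref{thm:matrix}(a) applies with
$R=1/t$ and $\mu=1$. So $(1-\epsilon)L_G\preceq L_H\preceq(1+\epsilon)L_G$ fails with
probability at most $2ne^{-t\,h(\epsilon)/C^2}$. This recovers the bound of
$O(\epsilon^{-2}\log n)$ trees from \cite{kks22}. For one tree it gives
$L_H\preceq O(\log n/\log\log n)L_G$ with high probability, which matches the lower
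bound in \cite{ks18} and can also be derived from \cite{e26}. Our proof applies to
every negatively correlated distribution with marginals $l_e$.
\end{remark}

\section{Lower Bounds}

We prove the three parts of Theorem~\ref{thm:lower} in order.

\subsection{The constant is at least two}

Let $\xi$ be uniform on $\{(1,0),(0,1)\}$. This is a $1$-homogeneous Strongly
Rayleigh vector. For $f(x)=|x_1-x_2|$ we have $\E f(\xi-p)=1$ and
$\E f(C(\xi^*-p))=C/2$. This proves (a).

\subsection{The exact trace inequality fails}

Let $\xi$ be uniform on the vectors in $\{0,1\}^4$ with an odd number of ones. Any
three coordinates are independent, and $\xi$ is never $\mathbf 0$ or $\one$. So
\eqref{eq:nc} holds with $p_i=1/2$. Consider the projections
\[
P_1=P_2=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
P_3=\frac1{10}\begin{pmatrix}1&3\\3&9\end{pmatrix},\qquad
P_4=\frac1{10}\begin{pmatrix}1&-3\\-3&9\end{pmatrix}.
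\]
Their sum is $P=\operatorname{diag}(2.2,\,1.8)$. Take $A_i=2\lambda P_i$ with
$\lambda>0$. Then $\sum_iZ_i=\pm\lambda(P-2P_j)$, with a uniform sign and an
independent uniform $j\in[4]$.

The traces of the second and fourth powers of $P-2P_j$ are $3.28$ and $10.4992$ for
$j\le2$. They are $4.72$ and $22.0192$ for $j\ge3$. So the left side of
\eqref{eq:tropp} is
\[
2+2\lambda^2+16.2592\,\frac{\lambda^4}{24}+O(\lambda^6).
\]
The right side is $\tr\exp(P\log\cosh\lambda)$. Since $3\tr P^2-2\tr P=16.24$, it
equals
\[
2+2\lambda^2+16.24\,\frac{\lambda^4}{24}+O(\lambda^6).
\]
Hence \eqref{eq:tropp} fails for small $\lambda$. This proves (b).

\subsection{A Laplace bound is not enough}

Fix an integer $L\ge3$, and put $\rho=(L-1)^{-1/2}$. We index the coordinates by
$\{-1,1\}^d$, write $\nu$ for the uniform distribution on this set, and let
$d\to\infty$. Draw $z$ from $\nu$. Given $z$, draw $v_1,\dots,v_L$ independently,
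each with independent coordinates and mean $\rho z$. Let
\[
\xi=\frac12\sum_{j=1}^L\mathbf e_{v_j},\qquad\text{so that}\qquad p=\E\xi=\frac L2\,\nu ,
\]
where $\mathbf e_v$ is a standard basis vector.

Let $(T_\rho g)(z)=\E[g(v_1)\mid z]$. Bonami's hypercontractive inequality
\cite{b70} states that $\|T_\rho g\|_L\le\|g\|_2$, with norms taken under $\nu$.
Therefore
\[
\E e^{\ip\theta\xi}=\|T_\rho e^{\theta/2}\|_L^L\le\nu[e^\theta]^{L/2}
\le\exp\Big(\frac L2\,\nu[e^\theta-1]\Big).
\]
So $\xi$ satisfies \eqref{eq:subpoisson}.

Call $u$ and $v$ \emph{close} if $\ip uv\ge\rho^2d/2$. Define a norm by
$\|y\|_\star=\max_B\sum_{v\in B}|y_v|$, where $B$ ranges over sets of pairwise close
points. By the law of large numbers, $v_1,\dots,v_L$ are pairwise close with
probability $1-o(1)$. So $\E\|\xi\|_\star=L/2-o(1)$. A uniform point is close to any
fixed point with probability $o(1)$, so $\|p\|_\star=o(1)$.

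The vector $N$ counts a $\mathrm{Poisson}(L/2)$ number of independent uniform points.
Its norm is at most one plus the number of close pairs among them. Hence
$\E\|N\|_\star\le1+o(1)$. It follows that $\xi-p\cx C(N-p)$ can hold for all $d$ only
if $C\ge L/2$. Since $L$ is arbitrary, this proves (c). \qed

\end{document}
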